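\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\TW}{TW}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\fO}{{\mathfrak O}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\cO}{{\mathcal O}}
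\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cEnd}{{\mathcal E}nd}
\newcommand{\tw}{{\mathrm{tw}}}
\newcommand{\ot}{\otimes}

\begin{document}

\title[Deformation Quantization of Orbifolds]{Deformation Quantization of Orbifolds and the Dolgushev--Etingof Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a finite group acting on a complex polynomial ring or, more generally, on a smooth affine variety with a semi-invariant volume form. We classify all formal deformations of the skew group algebra. They correspond bijectively to the Poisson deformations of one smooth variety, a crepant resolution in codimension three, which exists for every group. This extends Kontsevich's theorem to orbifolds. We deduce that every Hochschild $2$-cocycle supported off the identity lifts to a deformation, and that every invariant Poisson structure has an analogue of the symplectic reflection algebras. We prove the conjecture of Dolgushev and Etingof that quantized symplectic orbifolds have unobstructed deformations. In addition, we exhibit noncommutative Poisson structures that do not lift, so the Hochschild complex of a skew group algebra need not be formal.
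\end{abstract}

\maketitle

\section{Introduction}

Deformations of skew group algebras go by many names. They include the graded Hecke algebras of Drinfeld~\cite{Drinfeld} and Lusztig~\cite{Lusztig}, the symplectic reflection algebras of Etingof and Ginzburg~\cite{EG}, and Drinfeld orbifold algebras~\cite{HOT,SWorbifold}. Levandovskyy and Shepler~\cite{LS} introduced quantum Drinfeld Hecke algebras, in which the polynomial ring is itself deformed. In each case one sets commutators (or $q$-commutators) of vectors equal to terms of lower degree, and a Poincar\'e-Birkhoff-Witt theorem decides which terms are allowed. These algebras account for Hochschild $2$-cocycles with constant or linear coefficients (see also~\cite{SWHecke,NaiduW}). They leave two basic questions open: what are \emph{all} the deformations of a skew group algebra, and which cocycles lift to deformations?

For the trivial group, Kontsevich~\cite{Kontsevich} answered both questions. Deformations correspond to formal Poisson structures, and a class lifts exactly when its Gerstenhaber square vanishes. For other groups, the Gerstenhaber bracket has been computed by Halbout and Tang~\cite{HT}, Shepler and Witherspoon~\cite{SWbracket}, and Negron and Witherspoon~\cite{NegronW}. Classes of square zero are called noncommutative Poisson structures, and lifts have been constructed for special families of them. The symplectic case has also remained open. Dolgushev and Etingof~\cite{DE} conjectured that the skew group algebra of a quantized affine symplectic variety has unobstructed deformations. This is known for vector spaces~\cite{EG} and cotangent bundles~\cite{Etingof}; see~\cite{HTDunkl} for a construction for groups of order two.

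In this article, we answer both questions over $\C$ for every finite group. Let $G$ act faithfully on a smooth affine variety $X$ and preserve a volume form up to scalars; any linear action on a vector space qualifies. Let $G_0$ be the subgroup fixing the form. We delete from $X$ the fixed components of subgroups of $G_0$ that have codimension at least four, and we let $Y$ be the Hilbert scheme of $G_0$-orbits in what remains. The variety $Y$ is always smooth. Our main result (Theorem~\ref{main}) is a natural bijection
$$
\left\{\begin{array}{c}\text{formal deformations}\\ \text{of }\cO(X)\# G\end{array}\right\}
\ \longleftrightarrow\
\left\{\begin{array}{c}\text{equivariant formal deformations of }Y\\ \text{with a Poisson bracket}\\ \text{vanishing on the closed fiber}\end{array}\right\}
$$
between equivalence classes. For $G=1$ we have $Y=X$, and this is Kontsevich's theorem. We draw four consequences.
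\begin{itemize}
\item Every class in $\HH^2(\cO(X)\# G)$ supported off the identity lifts to a deformation, whatever its coefficients (Theorem~\ref{twistedlifts}).
\item Every invariant quantization of $X$, for any Poisson structure, extends to a family of deformations with one more parameter for each conjugacy class of reflections (Theorem~\ref{reflectionalgebras}).
\item The Dolgushev--Etingof conjecture holds (Theorem~\ref{DEtheorem}).
\item Some noncommutative Poisson structures do not lift, already for a group of order three acting on $\C^4$ (Theorem~\ref{counterexample}). Thus the literal extension of Kontsevich's theorem to orbifolds is false.
\end{itemize}
All of these results concern formal deformations in characteristic zero. They apply to quantum polynomial rings with formal parameters $q_{ij}=e^{\hbar\lambda_{ij}}$, but we make no claim for other quantum parameters or other characteristics.

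We rely on the formality theorem for smooth varieties and on the McKay equivalence of Bridgeland, King, and Reid~\cite{BKR}. When a quotient has a crepant resolution with a McKay equivalence, one expects deformations to pass between the two by the work of Keller~\cite{Keller} and Toda~\cite{Toda}, and Losev~\cite{LosevProcesi} obtains symplectic reflection algebras in this way. Most quotients have no crepant resolution. Our starting observation is that two bounds meet: the McKay equivalence is always available in codimension three, and deformation theory does not see codimension four. Namikawa~\cite{Namikawa} and Losev~\cite{LosevDerived} discard small subsets in a similar way for symplectic singularities. We also borrow Keller's triangular matrix algebras, the $T^1$-lifting method of Ran~\cite{Ran} and Kawamata~\cite{Kawamata}, and the deformation of Poisson structures by closed $2$-forms due to Hitchin~\cite{Hitchin} and Fiorenza and Manetti~\cite{FM}.

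Section~\ref{DefinitionsSection} contains definitions and examples, and Section~\ref{MCSection} collects the tools we need from Maurer--Cartan theory. We construct $Y$ in Section~\ref{ResolutionSection} and prove the classification in Section~\ref{ClassificationSection}. In Section~\ref{TwistedSection}, we lift cocycles supported off the identity. We construct the Poisson analogues of symplectic reflection algebras in Section~\ref{ReflectionSection} and use the construction to prove the Dolgushev--Etingof conjecture in Section~\ref{SymplecticSection}. We close in Section~\ref{ExampleSection} with an example of a noncommutative Poisson structure that does not lift.

\section{Deformations of Skew Group Algebras}\label{DefinitionsSection}

Throughout, $X$ is a connected smooth affine variety of dimension $n$ over $\C$, and $G$ is a finite group acting faithfully on $X$. We assume that $X$ has a nowhere vanishing $n$-form on which $G$ acts by a character, and we write $G_0$ for the kernel of that character. For a vector space $X$ we have $G_0=G\cap\mathrm{SL}(X)$, and for a symplectic action we have $G_0=G$. Put
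$$S=\cO(X),\qquad A=S\# G=\bigoplus_{g\in G}S\,t_g,\qquad A_0=S\# G_0\, ,$$
where $t_gf=g(f)t_g$ and $t_gt_h=t_{gh}$. The letter $R$ denotes a complete noetherian local $\C$-algebra with maximal ideal $\m$ and residue field $\C$.

\begin{definition}
A \emph{deformation} of $A$ over $R$ is a continuous $R$-bilinear associative product on $A\,\widehat\ot\,R$ that reduces to the product of $A$ modulo $\m$. Two deformations are \emph{equivalent} if they are related by an isomorphism that is the identity modulo $\m$. A deformation has a \emph{first-order term} in $\HH^2(A)\ot\m/\m^2$. A class $\kappa\in\HH^2(A)$ \emph{lifts} if $\hbar\kappa$ is the first-order term of a deformation over $\C[[\hbar]]$. We call $\kappa$ a \emph{noncommutative Poisson structure} if $[\kappa,\kappa]=0$.
\end{definition}

Every class that lifts is a noncommutative Poisson structure.

\begin{example}
A Drinfeld Hecke algebra with relations $vw-wv=\hbar\sum_g\kappa_g(v,w)t_g$ gives a deformation of $S(V)\# G$ whose first-order term has constant coefficients.
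\end{example}

\begin{example}\label{quantumexample}
Let $q_{ij}=e^{\hbar\lambda_{ij}}$ for a skew-symmetric complex matrix $(\lambda_{ij})$. The quantum polynomial ring $S_Q(V)$, with relations $v_jv_i=q_{ij}v_iv_j$, is a deformation of $S(V)$ after $\hbar$-adic completion. If $G\subset\mathrm{GL}(V)$ acts on it by automorphisms, then $S_Q(V)\# G$ and all of its further formal deformations are deformations of $S(V)\# G$.
\end{example}

The Hochschild cohomology of $A$ is well known (see~\cite{Farinati,GK,ACH}):
\begin{equation}\label{HKR}
\HH^i(A)=\Big(\bigoplus_{g\in G}\ \bigoplus_{Z}\ \Gamma\big(Z,\ \textstyle\bigwedge^{i-\codim Z}T_Z\ot\det N_Z\big)\,t_g\Big)^G .
\end{equation}
Here $Z$ runs over the components of $X^g$, and $N_Z$ is the normal bundle. The isomorphism is $S^G$-linear, and the bracket with an invariant vector field acts on $\HH^2(A)$ by the Lie derivative. An element $g$ acts on its own summand by its determinant on $N_Z$. Hence only elements of $G_0$ contribute, and $\codim Z\geq 2$ for such $g\neq1$.

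\begin{definition}
A \emph{reflection} is a pair $(g,Z)$ with $g\in G_0$ and $Z$ a component of $X^g$ of codimension two. We write $\cR$ for the set of reflections. For a bivector field $\pi$ on $X$, we write $\pi_Z$ for its image in $\Gamma(Z,\det N_Z)$.
\end{definition}

In degree two, Equation~\ref{HKR} reads
$$
\HH^2(A)=\Gamma(X,\textstyle\bigwedge^2T_X)^G\oplus\HH^2_\tw(A),\qquad
\HH^2_\tw(A)=\Big(\displaystyle\bigoplus_{(g,Z)\in\cR}\Gamma(Z,\det N_Z)\,t_g\Big)^G .
$$
The classes in $\HH^2_\tw(A)$ are those \emph{supported off the identity}.

We write $C(A)$ for the Hochschild cochain complex with the Gerstenhaber bracket. The group $G$ acts on $A_0$ by conjugation.

\begin{lemma}\label{reduction}
The dg Lie algebras $C(A)$ and $C(A_0)^G$ are quasi-isomorphic.
\end{lemma}

\begin{proof}
As $\C G$ is separable, the cochains that are balanced and bilinear over $\C G$ form a quasi-isomorphic subalgebra of $C(A)$. Such a cochain is the same as a $G$-equivariant linear map $S^{\ot p}\to A$. The maps with values in $A_0$ form a smaller subalgebra, with the same cohomology by Equation~\ref{HKR}. This smaller subalgebra also consists of the $G$-invariant cochains of $A_0$ that are balanced and bilinear over $\C G_0$, so it is quasi-isomorphic to $C(A_0)^G$.
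\end{proof}

\section{Maurer--Cartan Theory}\label{MCSection}

In this section, we fix conventions and state the results from deformation theory that we use. A general reference is~\cite{Manetti}.

We grade dg Lie algebras like the Hochschild complex, so that the bracket has degree $-1$. A \emph{Maurer--Cartan element} of $(\g,\partial)$ over $R$ is an $\alpha\in\g^2\,\widehat\ot\,\m$ with
$$F(\alpha):=\partial\alpha+\tfrac12[\alpha,\alpha]=0\, .$$
Gauge transformations come from $\g^1\,\widehat\ot\,\m$, and obstructions lie in $H^3(\g)$. We write $\Def(\g,R)$ for the set of gauge classes and put $d_\alpha=\partial+[\alpha,\cdot\,]$. The set $\Def(C(A),R)$ consists of the equivalence classes of deformations of $A$.

\begin{definition}
An $L_\infty$-morphism $\Phi:\g\to\g'$ is a \emph{deformation equivalence} if it is surjective on $H^1$, bijective on $H^2$, and injective on $H^3$. Equivalently, the cone of its linear part has no cohomology in degrees $1$ and $2$.
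\end{definition}

\begin{lemma}\label{comparison}
A deformation equivalence $\Phi:\g\to\g'$ has the following properties.
\begin{enumerate}
\item[(i)] It induces bijections $\Def(\g,R)\to\Def(\g',R)$, natural in $R$ and compatible with first-order terms and obstruction classes.
\item[(ii)] For any Maurer--Cartan element $a$ of $\g$ over $\C[[\hbar]]$, the derivative of $\Phi$ at $a$ induces an isomorphism
$$H^2(\g[[\hbar]],d_a)\cong H^2(\g'[[\hbar]],d_{\Phi(a)})\, .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the standard comparison theorem~\cite{GM,Manetti}. It is proved by induction on powers of $\m$, with corrections at step $k$ lying in $\m^k$, so it holds for complete as well as artinian $R$. For (ii), the cone of the derivative is $\hbar$-adically complete and torsion-free, and its reduction modulo $\hbar$ is exact in degrees $1$ and $2$. The cone itself is then exact in those degrees by successive approximation.
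\end{proof}

Now let $Y$ be a smooth quasi-projective variety with an action of $G$. Fix a finite cover by $G$-stable affine open sets $W_i$, and write $W_I$ for their intersections. Let $\mathcal F$ be a presheaf of complexes on the affine open subsets of $Y$. Its \emph{Thom--Whitney complex} $\TW(\mathcal F)$ consists of the families of elements of $\Omega(\Delta^I)\ot\mathcal F(W_I)$ that are compatible with restriction to faces. Here $\Omega(\Delta^I)$ is the algebra of polynomial differential forms on the simplex with vertex set $I$; we write $\partial$ for its differential. The complex $\TW(\mathcal F)$ is naturally quasi-isomorphic to the \v Cech complex of $\mathcal F$, and it inherits any product or bracket on $\mathcal F$.

Let $\cT=\bigoplus_{q\geq0}\bigwedge^qT_Y$ be the polyvector fields with the Schouten bracket, and let $\cT^+$ be the sum over $q\geq1$. For affine $W$, let $\cD(W)\subset C(\cO(W))$ be the polydifferential cochains. This inclusion is a quasi-isomorphism. We use Kontsevich's formality theorem~\cite{Kontsevich} in the global form given by Van den Bergh~\cite{VdB} and Calaque and Van den Bergh~\cite{CV} (see also~\cite{Yekutieli}).

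\begin{theorem}[\cite{Kontsevich,VdB,CV}]\label{formality}
For smooth affine $W$, there is a chain of $L_\infty$-quasi-isomorphisms between $\cT(W)$ and $\cD(W)$ that induces the Hochschild--Kostant--Rosenberg isomorphism on cohomology. The chain is natural for \'etale maps, and in particular for open immersions and automorphisms. The resulting isomorphism
$$\bigoplus_{p,q}H^p(Y,\textstyle\bigwedge^qT_Y)=H^\bullet(\TW(\cT))\longrightarrow H^\bullet(\TW(\cD))$$
is the Hochschild--Kostant--Rosenberg map composed with contraction by a characteristic class, so it is $\cO(Y)$-linear.
\end{theorem}

Suppose that $G_0$ acts trivially on $Y$, and put
$$\fP=\TW(\cT)^G,\qquad \fP^+=\TW(\cT^+)^G .$$

\begin{definition}
A \emph{Poisson deformation} of $Y$ over $R$ is a flat formal $R$-scheme $\cY$ with closed fiber $Y$, together with an extension to $\cY$ of the action of $G/G_0$ and an invariant $R$-bilinear Poisson bracket that vanishes modulo $\m$. Isomorphisms are equivariant Poisson isomorphisms that restrict to the identity of $Y$.
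\end{definition}

\begin{prop}\label{descent}
The set $\Def(\fP^+,R)$ consists of the isomorphism classes of Poisson deformations of $Y$ over $R$.
\end{prop}

\begin{proof}
Equivariant deformations of the smooth affine variety $W_I$ are trivial, and their automorphisms are exponentials of invariant vector fields. So Poisson deformations of $W_I$ form the Deligne groupoid of $\cT^+(W_I)^G$. Hinich's descent theorem~\cite{Hinich} identifies the groupoid of gluing data for these with the Deligne groupoid of $\fP^+$ when $R$ is artinian. Passing to the limit gives the general case.
\end{proof}

A first-order term thus has two parts. Its component in $H^0(Y,\bigwedge^2T_Y)$ is the leading term of the bracket, and its component in $H^1(Y,T_Y)$ is the Kodaira--Spencer class of $\cY$.

\section{Resolutions in Codimension Three}\label{ResolutionSection}

We now construct the variety $Y$. Define the \emph{rank} of a point $x\in X$ as the codimension in $T_xX$ of the subspace fixed by the stabilizer of $x$ in $G_0$. The points of rank at most three form a $G$-stable open set $U$, whose complement has codimension at least four.

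\begin{definition}
A \emph{$G_0$-cluster} in $U$ is an invariant finite subscheme whose coordinate ring is the regular representation of $G_0$. Let $Y$ be the irreducible component of the Hilbert scheme of $G_0$-clusters in $U$ that contains the free orbits. Let $\tau:Y\to U/G_0$ be the Hilbert--Chow morphism, and let $P$ be the vector bundle on $Y$ whose fiber at a cluster is its coordinate ring.
\end{definition}

The morphism $\tau$ is projective and birational. The algebra $A_0$ acts $\cO_Y$-linearly on $P$. The group $G$ acts compatibly on $A_0$, $Y$, and $P$, with $G_0$ acting trivially on $Y$. We write $\cA$ for the sheaf of algebras on $U/G_0$ defined by $A_0$. Coherent $\cA$-modules are the same as $G_0$-equivariant coherent sheaves on $U$.

\begin{prop}\label{resolution}
The variety $Y$ and the bundle $P$ have the following properties.
\begin{enumerate}
\item[(i)] $Y$ is smooth, and $\tau$ is crepant with fibers of dimension at most two.
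\item[(ii)] $\End(P)=A_0$, and $\Ext^i(P,P)=0=H^i(Y,\cO_Y)$ for $i=1,2$. If $U=X$, the vanishing holds for all $i>0$.
\item[(iii)] Let $W\subset Y$ be affine open, and put $B=\cO(W)$, $M=P(W)$, and $M^\vee=\Hom_B(M,B)$. Then evaluation $M^\vee\ot^L_{A_0}M\to B$ is a quasi-isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x$ have rank $k>0$ and stabilizer $\Gamma\subset G_0$. \'Etale locally at $x$, the variety $X$ is a product $N\times T$, where $N$ is a $k$-dimensional representation of $\Gamma$ and $\Gamma$ acts trivially on $T$. Correspondingly, $Y$ is $Y_N\times T$ for an irreducible variety $Y_N$ birational to $N/\Gamma$. The fiber of $\tau$ at $x$ therefore has dimension at most $k-1$. The points of rank $k$ form a set of dimension at most $n-k$, and $k\leq3$ on $U$. Hence
$$\dim\, (Y\times_{U/G_0}Y)\leq n+1\, .$$
The canonical bundle of $U$ is trivial as a $G_0$-sheaf. Under these two hypotheses, Bridgeland, King, and Reid~\cite[Theorem~1.1]{BKR} prove that $\tau$ is a crepant resolution and that
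$$\mathsf F=R\tau_*(P\ot-):\ D^b(\operatorname{coh}Y)\longrightarrow D^b(\operatorname{coh}\cA)$$
is an equivalence. This gives (i).

The left adjoint of $\mathsf F$ is $\mathsf L=P^\vee\ot^L_\cA-$, so the unit and counit of this adjunction are isomorphisms. The unit at $\cA$ gives $R\tau_*\cEnd(P)=\cA$. Hence
$$\Ext^i(P,P)=H^i(U,\cO_U)\ot\C G_0\, .$$
Since $X$ is smooth and affine and $X\setminus U$ has codimension at least four, we have $H^0(U,\cO_U)=S$ and $H^1(U,\cO_U)=H^2(U,\cO_U)=0$. As $\cO_Y$ is a direct summand of $\cEnd(P)$, part (ii) follows.

The cohomology sheaves of $\mathsf{LF}(E)$ commute with filtered colimits in $E$, so the counit is an isomorphism for every quasi-coherent sheaf $E$. Take $E=j_*\cO_W$, where $j:W\to Y$ is the inclusion. Then $\mathsf F(E)$ is the $\cA$-module associated with the $A_0$-module $M$. On sections over $W$, the counit is the evaluation map in (iii).
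\end{proof}

\section{Classification of Deformations}\label{ClassificationSection}

In this section, we compare the Hochschild complex of $A$ with the polyvector fields on $Y$ and deduce the classification.

\begin{theorem}\label{morphism}
There is a deformation equivalence $\Phi:C(A)\to\fP$. On cohomology, it is the restriction to $G$-invariants of a map
$$\Theta:\ \HH^i(A_0)\longrightarrow\bigoplus_{p+q=i}H^p(Y,\textstyle\bigwedge^qT_Y)$$
that is $G$-equivariant, is $S^{G_0}$-linear, and preserves brackets. The map $\Theta$ is bijective for $i\leq2$ and injective for $i=3$. If $U=X$, it is bijective for all $i$.
\end{theorem}

\begin{proof}
Let $W$, $B$, and $M$ be as in Proposition~\ref{resolution}. Following Keller~\cite{Keller}, we form the triangular algebra $\left(\begin{smallmatrix}A_0&M\\0&B\end{smallmatrix}\right)$. Its Hochschild complex relative to the two diagonal idempotents is the dg Lie algebra
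$$C(A_0)\ \oplus\ C(B)\ \oplus\ \widetilde\cM(W)[-1],\qquad
\widetilde\cM(W)=\bigoplus_{p,q\geq0}\Hom_\C(A_0^{\ot p}\ot M\ot B^{\ot q},M)\, .$$
Let $\cM(W)\subset\widetilde\cM(W)$ consist of the cochains that are polydifferential in the arguments from $M$ and $B$, for each choice of the arguments from $A_0$. Then
$$\ft(W)=C(A_0)\oplus\cD(W)\oplus\cM(W)[-1]$$
is a dg Lie subalgebra. Differential operators localize, so $\ft$ is a presheaf on the affine open subsets of $Y$. The projections $\ft(W)\to C(A_0)$ and $\ft(W)\to\cD(W)$ are surjective morphisms of dg Lie algebras. Up to shift and sign, their kernels are the cones of
$$r:\cD(W)\to\cM(W)\qquad\text{and}\qquad \ell:C(A_0)\to\cM(W)\, ,$$
respectively, where $r(\psi)(m,b_1,\ldots,b_q)=m\,\psi(b_1,\ldots,b_q)$ and $\ell(\phi)(a_1,\ldots,a_p,m)=\phi(a_1,\ldots,a_p)\,m$. We examine these maps in three steps.

(a) The bar complex $\Hom_\C(M\ot B^{\ot\bullet},M)$ is a resolution of $\End_B(M)$, and so is its polydifferential subcomplex. Indeed, $M$ is a summand of a free module of finite rank, so we may replace its first occurrence by $B$. The usual contracting homotopy then inserts $1$ as first argument, and it preserves polydifferential operators. Filtering by $p$, we see that both inclusions
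$$C(A_0,\End_BM)\subset\cM(W)\subset\widetilde\cM(W)$$
are quasi-isomorphisms.

(b) By Proposition~\ref{resolution}(iii), the bar complex $K_\bullet=M^\vee\ot A_0^{\ot\bullet}\ot M$ is a resolution of $B$. Let $\operatorname{Bar}B$ be the bar resolution of the bimodule $B$. Since $M$ is dual to $M^\vee$,
$$\widetilde\cM(W)=\Hom_{B\ot B}(K_\bullet\ot_B\operatorname{Bar}B,\ B)\, .$$
The map $K_\bullet\ot_B\operatorname{Bar}B\to\operatorname{Bar}B$ is a morphism of projective bimodule resolutions of $B$. It therefore induces a quasi-isomorphism $C(B)\to\widetilde\cM(W)$, which extends $r$. By (a), the map $r$ is a quasi-isomorphism. Hence so is $\ft(W)\to C(A_0)$.

(c) Let $E$ be the \v Cech complex of $\cEnd(P)$, a complex of $A_0$-bimodules. By (a), $\TW(\cM)$ is quasi-isomorphic to $C(A_0,E)$, and $\ell$ is induced by the map $A_0\to E$. By Proposition~\ref{resolution}(ii), the cone of $A_0\to E$ has no cohomology in degrees at most two. The same then holds for the cone of $C(A_0)\to C(A_0,E)$. So $\ell:\HH^i(A_0)\to H^i(\TW(\cM))$ is bijective for $i\leq2$ and injective for $i=3$. It is bijective for all $i$ if $U=X$.

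Now regard $C(A_0)$ as a constant presheaf. We have $G$-equivariant morphisms of dg Lie algebras
$$C(A_0)\xrightarrow{\ \sim\ }\TW(C(A_0))\xleftarrow{\ \sim\ }\TW(\ft)\longrightarrow\TW(\cD)\, .$$
The first is a quasi-isomorphism because a simplex is contractible, and the second by (b). The resulting map on cohomology is $r^{-1}\ell$ up to sign. It is $S^{G_0}$-linear, since a function in $S^{G_0}$ acts on $P$ in the same way through $A_0$ as through $\cO_Y$. Theorem~\ref{formality} continues the chain equivariantly to $\TW(\cT)$. This defines $\Theta$, and (c) gives its stated properties. To obtain $\Phi$, take $G$-invariants, apply Lemma~\ref{reduction}, and invert the quasi-isomorphisms.
\end{proof}

Since $H^2(Y,\cO_Y)=0$, the target of $\Theta$ in degree two is $H^0(Y,\bigwedge^2T_Y)\oplus H^1(Y,T_Y)$. The next lemma matches this decomposition with Equation~\ref{HKR}.

\begin{lemma}\label{firstorder}
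Each $G_0$-invariant vector field $v$ and bivector field $\pi$ on $X$ extends from the free locus of $X/G_0$ to a field $v_Y$ or $\pi_Y$ on $Y$. Moreover,
$$\Theta(v)=v_Y,\qquad \Theta(\pi)\in\pi_Y+H^1(Y,T_Y),\qquad \Theta(\HH^2_\tw(A_0))=H^1(Y,T_Y)\, .$$
\end{lemma}

\begin{proof}
Let $W=X'/G_0$, where $X'\subset X$ is an invariant affine open set on which $G_0$ acts freely. Then $M=\cO(X')$. The first-order deformation of $\cO(X')$ given by $\pi$ deforms $A_0$, $M$, and $B$ simultaneously, so it defines a cocycle in $\ft(W)$. Hence the bivector component of $\Theta(\pi)$ restricts to $\pi$ on $W$. Likewise $v$ defines a derivation of the triangular algebra, and $H^1(Y,\cO_Y)=0$, so $\Theta(v)=v_Y$. Finally, $\HH^2_\tw(A_0)$ and $H^1(Y,T_Y)$ are the $S^{G_0}$-torsion submodules of the source and target of $\Theta$.
\end{proof}

We can now classify deformations.

\begin{theorem}\label{main}
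For every $R$, there is a bijection, natural in $R$, between
\begin{enumerate}
\item[(i)] equivalence classes of deformations of $\cO(X)\# G$ over $R$, and
\item[(ii)] isomorphism classes of Poisson deformations of $Y$ over $R$.
\end{enumerate}
On first-order terms it is given by $\Theta$.
\end{theorem}

\begin{proof}
As a complex, $\fP$ is the direct sum of $\fP^+$ and $\TW(\cO_Y)^G$. The second summand has no cohomology in degrees $1$ and $2$, so the inclusion $\fP^+\subset\fP$ is a deformation equivalence. Theorem~\ref{morphism} and Lemma~\ref{comparison} give
$$\Def(C(A),R)\cong\Def(\fP,R)\cong\Def(\fP^+,R)\, ,$$
and Proposition~\ref{descent} identifies the last set with (ii).
\end{proof}

Over $\C[[\hbar]]$ we may divide the bracket by $\hbar$. This gives an exact criterion for lifting.

\begin{cor}\label{criterion}
Let $\kappa\in\HH^2(A)$ and write $\Theta(\kappa)=\pi_Y+\xi$ with $\xi\in H^1(Y,T_Y)$. Then $\kappa$ lifts if and only if $Y$ has an equivariant formal deformation over $\C[[\hbar]]$, with Kodaira--Spencer class $\xi$, to which $\pi_Y$ extends as an invariant Poisson structure.
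\end{cor}

\section{Cocycles Supported Off the Identity}\label{TwistedSection}

For a linear action, classes in $\HH^2_\tw(A)$ have square zero~\cite{SWbracket,NegronW}, and those with constant coefficients lift~\cite{SWHecke}. In this section, we show that all of them lift. We begin with a $T^1$-lifting lemma for threefolds, in the manner of~\cite{Ran,Kawamata}.

\begin{lemma}\label{threefold}
Let $Y'$ be a smooth threefold over a field $K$ of characteristic zero, with trivial canonical bundle. Suppose that $H^3$ vanishes on all quasi-coherent sheaves and that
$$H^1(Y',\cO)=H^2(Y',\cO)=H^2(Y',\Omega^1)=0\, .$$
Then every deformation $\cY'$ of $Y'$ over $K_k=K[\hbar]/(\hbar^{k+1})$ extends to $K_{k+1}$.
\end{lemma}

\begin{proof}
Write $T$ and $\Omega^q$ for the relative sheaves of $\cY'$ over $K_k$. The volume form lifts because $H^1(Y',\cO)=0$. So $\Omega^3\cong\cO_{\cY'}$ and $T\cong\Omega^2$. Filtering by powers of $\hbar$, we find that $H^p(\cY',\Omega^q)$ vanishes for $p\geq3$, for $p>0$ with $q\in\{0,3\}$, and for $(p,q)=(2,1)$. The Hodge--de Rham spectral sequence then gives
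$$H^2(\cY',T)\cong H^2(\cY',\Omega^2)\cong H^4_{\mathrm{dR}}(\cY'/K_k)\cong H^4_{\mathrm{dR}}(Y'/K)\ot_KK_k\, .$$
The last step is the invariance of de Rham cohomology under nilpotent thickenings in characteristic zero. Thus $H^2(\cY',T)$ is a free $K_k$-module. Its reduction modulo $\hbar$ is $H^2(Y',T_{Y'})$, since $H^3$ vanishes. Hence multiplication by $\hbar^k$ is an injection $H^2(Y',T_{Y'})\to H^2(\cY',T)$.

Represent $\cY'$ by a polynomial $\alpha\in\hbar\TW(T_{Y'})[\hbar]$ with $F(\alpha)\equiv\hbar^{k+1}o$ modulo $\hbar^{k+2}$. The class of $o$ is the obstruction to extending $\cY'$. Differentiating in $\hbar$ gives
$$d_\alpha(d\alpha/d\hbar)\equiv(k+1)\hbar^ko\pmod{\hbar^{k+1}}\, .$$
The complex $(\TW(T_{Y'})\ot_KK_k,d_\alpha)$ computes $H^\bullet(\cY',T)$. So $\hbar^k$ annihilates the class of $o$, which is therefore zero.
\end{proof}

\begin{theorem}\label{twistedlifts}
Every class in $\HH^2_\tw(A)$ lifts to a deformation of $A$.
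\end{theorem}

\begin{proof}
We may assume $n\geq3$, since otherwise $\HH^3(A)=0$. By Lemma~\ref{firstorder} and Corollary~\ref{criterion}, it suffices to extend each equivariant deformation $\cY$ of $Y$ over $\C[\hbar]/(\hbar^{k+1})$ to the next order. Let $o\in H^2(Y,T_Y)^G$ be the obstruction.

Give $\cY$ the zero bracket. It then corresponds to a deformation of $A$, whose obstruction $o'\in\HH^3(A)$ satisfies $\Theta(o')=o$ by Lemma~\ref{comparison}. By Equation~\ref{HKR}, the components of $o'$ are sections of vector bundles on irreducible varieties $Z$ of dimension at least $n-3$. Fix such a $Z$. Since $\Theta$ is injective on $\HH^3$ and $S^{G_0}$-linear, it is enough to find a function in $S^{G_0}$ that annihilates $o$ and does not vanish identically on $Z$.

Choose $f_1,\ldots,f_{n-3}\in S^{G_0}$ that are algebraically independent on $Z$, and put $K=\C(f_1,\ldots,f_{n-3})$. We show that $o$ vanishes in $H^2(Y,T_Y)\ot_{\C[f]}K$. Let $Y'$ be the generic fiber of $f:Y\to\mathbb A^{n-3}$. It is a smooth threefold over $K$ with trivial canonical bundle. The set $X\setminus U$ has dimension at most $n-4$, so it misses the generic fiber of $X\to\mathbb A^{n-3}$. Therefore $\tau$ makes $Y'$ projective over an affine variety, with fibers of dimension at most two. Hence $H^3$ vanishes on $Y'$. Also $H^p(Y',\cO)=0$ for $p>0$, by Proposition~\ref{resolution}(ii) applied to invariant affine open subsets of $U$.

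For such an open subset $X'\subset U$, Theorem~\ref{morphism} embeds $H^2(\tau^{-1}(X'/G_0),\bigwedge^{n-1}T_Y)$ in $\HH^{n+1}(\cO(X')\# G_0)$, which is zero by Equation~\ref{HKR}. As $\bigwedge^{n-1}T_Y\cong\Omega^1_Y$, we obtain $R^2\tau_*\Omega^1_Y=0$. The sheaf $\Omega^1_{Y'/K}$ is a quotient of $\Omega^1_Y|_{Y'}$, and $H^2$ is right exact on $Y'$. So $H^2(Y',\Omega^1_{Y'/K})=0$, and Lemma~\ref{threefold} applies to $Y'$.

The functions $f_i$ lift to $\cY$ because $H^1(Y,\cO_Y)=0$. Inverting all nonzero polynomials in these lifts gives a deformation of $Y'$ over $K[\hbar]/(\hbar^{k+1})$. It extends to the next order by the lemma. Since obstruction classes commute with localization, $o$ is annihilated by a nonzero polynomial in the $f_i$. Such a polynomial does not vanish identically on $Z$.
\end{proof}

\section{Poisson Reflection Algebras}\label{ReflectionSection}

The first-order term of a symplectic reflection algebra has the form
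$$\hbar\,\pi+\sum_{(g,Z)\in\cR}c(g,Z)\,\pi_Z\,t_g\, ,$$
where $\pi$ is a constant symplectic bivector and $c$ is a conjugation-invariant function on $\cR$. In this section, we construct deformations with such a first-order term for every invariant Poisson structure $\pi$, however degenerate.

We first locate these classes on $Y$. Let $\mathcal E$ be the complex vector space spanned by the prime divisors of $Y$ whose images under $\tau$ have codimension two. Each $D\in\mathcal E$ has a Chern class $[D]\in H^1(Y,\Omega^1_Y)$. A bivector field $\pi_Y$ defines a map $\pi_Y^\sharp:\Omega^1_Y\to T_Y$ by $df\mapsto[\pi_Y,f]$.

\begin{lemma}\label{divisors}
There is a $G$-equivariant linear bijection $D\mapsto c_D$ from $\mathcal E$ to the space of $G_0$-invariant functions on $\cR$ such that
$$\Theta\Big(\sum_{(g,Z)\in\cR}c_D(g,Z)\,\pi_Z\,t_g\Big)=\pi_Y^\sharp[D]$$
for every $G_0$-invariant bivector field $\pi$ on $X$.
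\end{lemma}

\begin{proof}
Fix $D$ and put $\mu(\pi)=\Theta^{-1}(\pi_Y^\sharp[D])$, which lies in $\HH^2_\tw(A_0)$ by Lemma~\ref{firstorder}. The map $\mu$ is $S^{G_0}$-linear. It also commutes with the Lie derivative along any invariant vector field $v$. Indeed, $\Theta$ preserves brackets, and the Lie derivative of a Chern class along $v_Y$ is the differential of a class in $H^1(Y,\cO_Y)=0$.

Fix a reflection $(g,Z)$ and a general point $x\in Z$, with stabilizer $\Gamma\subset G_0$. Choose formal coordinates $y_1,y_2,z_1,\ldots,z_{n-2}$ at $x$ such that $\Gamma$ fixes the $z_j$ and acts on $y_1,y_2$ through $\mathrm{SL}_2$. After completion, the $(g,Z)$-component of $\mu$ is a continuous map from $\Gamma$-invariant formal bivector fields to $\C[[z]]\,\partial_{y_1}\wedge\partial_{y_2}$. It is $\C[[z]]$-linear, and by density it commutes with all $\Gamma$-invariant formal vector fields. The field $y_1\partial_{y_1}+y_2\partial_{y_2}$ acts on the target with weight $-2$, and the part of $\pi$ of weight $-2$ is $\pi_Z$. So this component of $\mu(\pi)$ is $c(z)\pi_Z$ for a series $c(z)$ independent of $\pi$. Commutation with the $\partial_{z_j}$ shows that $c(z)$ is a constant, which we call $c_D(g,Z)$. Some invariant $\pi$ has $\pi_Z(x)\neq0$, so the constant is unique. Uniqueness gives linearity and equivariance of $D\mapsto c_D$.

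Suppose $D\neq0$. Over a general point $x$ of a suitable $Z$, the variety $Y$ is \'etale locally $\Sigma\times\mathbb A^{n-2}$, where $\Sigma$ is the minimal resolution of $\C^2/\Gamma$, and $D$ comes from a nonzero exceptional divisor $D_\Sigma$ on $\Sigma$. The intersection form is negative definite, so $D_\Sigma\cdot C\neq0$ for some exceptional curve $C$. Choose $\pi$ with $\pi_Z(x)\neq0$. Then the $\bigwedge^2T_\Sigma$-component of $\pi_Y$ is nondegenerate along $C$ and identifies $\Omega^1_C$ with $N_{C/\Sigma}$. The image of $\pi_Y^\sharp[D]$ in $H^1(C,N_{C/\Sigma})\cong\C$ is thus a nonzero multiple of $D_\Sigma\cdot C$. Hence $c_D\neq0$.

Finally, the correspondence of Ito and Reid~\cite{IR} is a canonical bijection between the exceptional curves of $\Sigma$ and the nontrivial conjugacy classes of $\Gamma$: it assigns to $g$ the monomial valuation defined by its eigenvalues. Applied along each $Z$, it matches the prime divisors spanning $\mathcal E$ with the $G_0$-orbits on $\cR$. So the injection $D\mapsto c_D$ is a bijection.
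\end{proof}

Next we deform Poisson structures by closed $2$-forms, adapting~\cite{Hitchin,FM}. Let $\fO=\TW(\Omega^\bullet_Y)^G$, with total differential $\partial+d$. It computes $H^\bullet_{\mathrm{dR}}(Y)^G$. For $\beta\in\fP[[\hbar]]$ of degree two, define a homomorphism of graded algebras
$$\beta^\sharp:\fO[[\hbar]]\to\fP[[\hbar]]$$
as follows. Over each $W_I$, it is the identity on $\Omega(\Delta^I)\ot\cO(W_I)$ and sends $df$ to $[\beta,f]$. The operator
\begin{equation}\label{defect}
d_\beta\circ\beta^\sharp-\beta^\sharp\circ(\partial+d)
\end{equation}
is a derivation along $\beta^\sharp$. It vanishes on $\Omega(\Delta^I)\ot\cO(W_I)$ and sends $df$ to $d_\beta^2f=[F(\beta),f]$. It therefore depends linearly on $F(\beta)$. In particular, $\beta^\sharp$ is a chain map when $F(\beta)=0$.

\begin{lemma}\label{flow}
Let $\beta\in\fP^+[[\hbar]]$ have degree two, satisfy $F(\beta)=0$, and reduce to a global bivector field modulo $\hbar$. Let $\gamma_1,\ldots,\gamma_b\in\fO^2$ be closed. Then there is $\beta(s)\in\fP^+[[\hbar,s_1,\ldots,s_b]]$ with $F(\beta(s))=0$ and
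$$\beta(s)\equiv\beta+\sum_is_i\,(\beta^\sharp\gamma_i-d_\beta x_i)\pmod{(s)^2}$$
for some $x_i$ of degree one in $\TW(\cO_Y)^G[[\hbar]]$.
\end{lemma}

\begin{proof}
Put $\gamma=\sum s_i\gamma_i$, and solve the differential equation
$$\frac{d\beta_\epsilon}{d\epsilon}=\beta_\epsilon^\sharp\,\gamma,\qquad\beta_0=\beta\, ,$$
order by order in $s$. The coefficient of each monomial in $s$ is polynomial in $\epsilon$. We have $dF(\beta_\epsilon)/d\epsilon=d_{\beta_\epsilon}(\beta_\epsilon^\sharp\gamma)$. As $\gamma$ is closed, the right side is the value on $\gamma$ of the operator~(\ref{defect}) for $\beta_\epsilon$. It is linear in $F(\beta_\epsilon)$, with coefficients in the ideal $(s)$. Induction on the order in $s$ gives $F(\beta_\epsilon)=0$. Setting $\epsilon=1$, we obtain a solution in $\fP[[\hbar,s]]$ congruent to $\beta+\beta^\sharp\gamma$ modulo $(s)^2$.

It remains to remove its component in $\TW(\cO_Y)$. The quotient $(\fP/\fP^+)[[\hbar]]$, with differential induced by $d_\beta$, reduces to $\TW(\cO_Y)^G$ modulo $\hbar$. It is therefore exact in degree two. Suppose the unwanted component vanishes modulo $(s)^k$, with $k\geq1$. By the Maurer--Cartan equation, its terms of order $k$ are cocycles in this quotient, and hence coboundaries. A gauge transformation of order $k$ in $s$, with coefficients in $\TW(\cO_Y)^G[[\hbar]]$, removes them. These transformations converge $(s)$-adically.
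\end{proof}

Now let $\star$ be a $G$-invariant deformation of $S$ over $\C[[\hbar]]$ with first-order term $\hbar\pi$. One exists for each invariant Poisson structure $\pi$, by Theorem~\ref{formality} applied to $X$. Put
$$A_\hbar=(S[[\hbar]],\star)\# G\, .$$
Let $a$ be the Maurer--Cartan element of $C(A)$ defining $A_\hbar$, and choose a Maurer--Cartan element $\alpha$ of $\fP^+$ that is gauge equivalent to $\Phi(a)$.

Let $\rho$ be the automorphism of the dg Lie algebra $\fP((\hbar))$ that multiplies $q$-vector fields by $\hbar^{q-1}$. In degree two, $\fP^+$ involves only vector and bivector fields. So $\beta=\rho^{-1}(\alpha)$ lies in $\fP^+[[\hbar]]$ and satisfies $F(\beta)=0$. Lemma~\ref{firstorder} shows that $\beta\equiv\pi_Y$ modulo $\hbar$.

Given closed elements $\gamma_i\in\fO^2$, Lemma~\ref{flow} supplies $\beta(s)$. Then
\begin{equation}\label{family}
\alpha(s)=\rho(\beta(s))
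\end{equation}
lies in $\fP^+[[\hbar,s]]$ and vanishes at $\hbar=s=0$. It is thus a Maurer--Cartan element over $\C[[\hbar,s]]$, with $\alpha(0)=\alpha$. By Lemma~\ref{comparison}, it is gauge equivalent to $\Phi(a(s))$ for a deformation $a(s)$ of $A$, and $a(0)$ is gauge equivalent to $a$. After a gauge transformation independent of $s$, we have $a(0)=a$.

\begin{theorem}\label{reflectionalgebras}
Let $\pi$ be any $G$-invariant Poisson structure on $X$, and let $A_\hbar$ be as above. Let $c(g,Z)$ be indeterminates, one for each $G$-orbit on $\cR$. There is a deformation of $A$ over $\C[[\hbar,c]]$ that specializes to $A_\hbar$ at $c=0$ and has first-order term
$$\hbar\,\pi+\sum_{(g,Z)\in\cR}c(g,Z)\,\pi_Z\,t_g\, .$$
\end{theorem}

\begin{proof}
By Lemma~\ref{divisors}, the characteristic functions of the $G$-orbits on $\cR$ correspond to $G$-invariant elements $D_i\in\mathcal E$. Represent the Chern class of $D_i$ by a closed element $\gamma_i$ of $\TW(\Omega_Y^{\geq1})^G$. Its component $\gamma_i^1$ in $\TW(\Omega^1_Y)$ represents $[D_i]$. Form the deformation $a(s)$ above, and identify the $s_i$ with the $c(g,Z)$.

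The coefficient of $\hbar$ in the first-order term is $\pi$, since $a(0)=a$. Modulo $\hbar$, the coefficient of $s_i$ in $\beta(s)$ is $\pi_Y^\sharp\gamma_i-\partial x_i-[\pi_Y,x_i]$. It has no component in $\TW(\cO_Y)$, so $\partial x_i\equiv0$. Because $H^1(Y,\cO_Y)=0$, both $x_i$ and $[\pi_Y,x_i]$ are $\partial$-exact modulo $\hbar$. The map $\rho$ kills the bivector component modulo $\hbar$. So the coefficient of $s_i$ in the first-order term of $\alpha(s)$ is the class of $\pi_Y^\sharp\gamma_i^1$, namely $\pi_Y^\sharp[D_i]$. Lemma~\ref{divisors} gives the result.
\end{proof}

\begin{example}
In Example~\ref{quantumexample}, let $n=4$ and $\lambda_{13}=\lambda_{24}=1$, with the other entries above the diagonal equal to zero. Then $S_Q(V)$ is a tensor product of two quantum planes. Let $G$ be generated by the element $g$ exchanging $v_1$ with $v_2$ and $v_3$ with $v_4$. On the fixed plane $Z$, the bracket of $v_1-v_2$ with $v_3-v_4$ is a nonzero multiple of $v_1v_3$. Theorem~\ref{reflectionalgebras} thus deforms $S_Q(V)\# G$ in the direction of a cocycle with quadratic coefficient at $t_g$. In a quantum Drinfeld Hecke algebra, these coefficients are constant.
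\end{example}

\section{Symplectic Orbifolds}\label{SymplecticSection}

In this section, we assume that $X$ is symplectic, that $G$ preserves the symplectic form, and that $\pi$ is the corresponding Poisson structure. Thus $G_0=G$. Let $A_\hbar$ be as in Section~\ref{ReflectionSection}, for any invariant quantization $\star$ of $\pi$. Hochschild cochains of $A_\hbar[\hbar^{-1}]$ are understood to be $\hbar$-adically continuous, so they form the complex $(C(A)((\hbar)),d_a)$. Dolgushev and Etingof~\cite{DE} identified its cohomology with the Chen--Ruan cohomology of $X/G$, and they conjectured that the deformations of $A_\hbar[\hbar^{-1}]$ are unobstructed. We prove this and show in addition that a versal family is defined before $\hbar$ is inverted.

\begin{theorem}\label{DEtheorem}
Let $b=\dim H^2_{\mathrm{dR}}(Y)$. There is a deformation $a(s)$ of $\cO(X)\# G$ over $\C[[\hbar,s_1,\ldots,s_b]]$ that specializes to $A_\hbar$ at $s=0$ and whose derivatives $\partial a/\partial s_i$ at $s=0$ form a basis of $\HH^2(A_\hbar[\hbar^{-1}])$ over $\C((\hbar))$. In particular, the deformations of $A_\hbar[\hbar^{-1}]$ are unobstructed.
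\end{theorem}

\begin{proof}
Choose closed $\gamma_1,\ldots,\gamma_b\in\fO^2$ representing a basis of $H^2_{\mathrm{dR}}(Y)$. Form $\beta$, $\alpha(s)$, and $a(s)$ as in Equation~\ref{family}.

The top exterior power of $\pi$ vanishes nowhere and $\tau$ is crepant, so $\pi_Y$ is nondegenerate on $Y$. Modulo $\hbar$, the map $\beta^\sharp$ is induced by the isomorphism $\pi_Y^\sharp:\Omega^1_Y\to T_Y$. Hence $\beta^\sharp$ is bijective, and
$$\rho\circ\beta^\sharp:\ (\fO((\hbar)),\partial+d)\longrightarrow(\fP((\hbar)),d_\alpha)$$
is an isomorphism of complexes. By Lemma~\ref{flow}, the derivative $\partial\alpha/\partial s_i$ at $s=0$ is cohomologous to $\rho(\beta^\sharp\gamma_i)$. These derivatives therefore form a basis of $H^2(\fP((\hbar)),d_\alpha)$.

The families $\alpha(s)$ and $\Phi(a(s))$ are gauge equivalent. At $s=0$, the gauge transformation gives an isomorphism of the twisted complexes, which matches the derivatives of the two families up to coboundaries. By Lemma~\ref{comparison}(ii), the classes of $\partial a/\partial s_i$ form a basis of $\HH^2(A_\hbar[\hbar^{-1}])$.

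Inverting $\hbar$ in each coefficient of $a(s)$ gives a deformation over $\C((\hbar))[[s]]$ with bijective Kodaira--Spencer map. Such a family is versal. Since its base is a power series ring, every obstruction vanishes.
\end{proof}

\begin{example}
Let $X=(\C^*)^{2k}$, and let $G$ be any finite subgroup of $\mathrm{Sp}_{2k}(\Z)$. Take for $\star$ the product of the quantum torus with $q=e^\hbar$. Theorem~\ref{DEtheorem} gives a versal deformation, with smooth base, of the skew group algebra of the quantum torus. Double affine Hecke algebras are deformations of this kind for Weyl groups. Here $G$ need not preserve any Lagrangian sublattice.
\end{example}

\section{Example}\label{ExampleSection}

We have seen that invariant Poisson structures lift, and that classes supported off the identity lift. In this section, we use Corollary~\ref{criterion} to show that the sum of two such classes may fail to lift, even when their bracket vanishes.

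Let $X=\C^4$ with coordinates $x,y,z,w$. Let $G$ be generated by $g=\diag(\zeta,\zeta^{-1},1,1)$, where $\zeta$ is a primitive $m$-th root of unity and $m\geq3$. For $c\in\C^{m-1}$, put
$$\kappa_c=xy\ \partial_z\wedge\partial_w+z\sum_{j=1}^{m-1}c_j\ \partial_x\wedge\partial_y\ t_{g^j}\ \in\HH^2(A)\, .$$

\begin{theorem}\label{counterexample}
Each $\kappa_c$ is a noncommutative Poisson structure. For $c$ outside a finite union of hyperplanes, $\kappa_c$ does not lift. In particular, the dg Lie algebra $C(\C[x,y,z,w]\# G)$ is not formal.
\end{theorem}

\begin{proof}
Put $u=xy$, $u_+=x^m$, and $u_-=y^m$. Here $U=X$ and $Y=\Sigma\times\mathbb A^2$, where $\Sigma$ is the minimal resolution of the surface $u_+u_-=u^m$. Let $\mathfrak a=\{(a_1,\ldots,a_m)\in\C^m:\sum a_i=0\}$. The family of surfaces
$$u_+u_-=(u-a_1)\cdots(u-a_m)$$
has a simultaneous resolution over $\mathfrak a$. Its Kodaira--Spencer map is an isomorphism $a\mapsto\xi_a$ from $\mathfrak a$ to $H^1(\Sigma,T_\Sigma)$ (see~\cite{Brieskorn,BW}). As $H^1(\Sigma,\cO_\Sigma)=0$, we have $H^1(Y,T_Y)=\mathfrak a\ot\C[z,w]$.

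We first compute $\Theta(\kappa_c)$. Let $\pi=u\,\partial_z\wedge\partial_w$. The field $x\partial_x+y\partial_y$ acts with weight $2$ on $\pi$ and with weight $-2$ on $\HH^2_\tw(A)$. So Lemma~\ref{firstorder} gives $\Theta(\pi)=\pi_Y$. The map $\Theta$ also matches the elements of $\HH^2_\tw(A)$ and of $H^1(Y,T_Y)$ that commute with $\partial_z$ and $\partial_w$. Hence there is a linear bijection $c\mapsto a$ with
$$\Theta(\kappa_c)=\pi_Y+z\,\xi_a\, .$$

We have $[\pi_Y,\pi_Y]=0$, and $[z\xi_a,z\xi_a]$ lies in $H^2(Y,T_Y)=0$. The remaining bracket is
$$[z\xi_a,\pi_Y]=\pm z\,\xi_a(u)\,\partial_z\wedge\partial_w\pm u\,\xi_a\wedge\partial_w\, .$$
Its first term vanishes since $\xi_a(u)\in H^1(\Sigma,\cO_\Sigma)=0$. Its second vanishes since $u$ annihilates $\HH^2_\tw(A)\cong H^1(Y,T_Y)$. As $\Theta$ is injective on $\HH^3(A)$, we conclude that $[\kappa_c,\kappa_c]=0$.

Now suppose that the $a_i$ are distinct and that $\kappa_c$ lifts. Corollary~\ref{criterion} gives a formal deformation $\cY$ of $Y$ with Kodaira--Spencer class $z\xi_a$, and a Poisson bracket on $\cY$ extending $\pi_Y$. Two extensions of a deformation of $Y$ to the next order differ by an element of $H^1(Y,T_Y)=\mathfrak a\ot\C[z,w]$. By induction on the order, $\cY$ is therefore pulled back from the simultaneous resolution along some $(r_1,\ldots,r_m)$ with
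$$r_i\in\C[z,w][[\hbar]],\qquad r_i\equiv\hbar\,a_iz\pmod{\hbar^2}\, .$$
Its ring of global functions is
$$\cO(\cY)=\C[u_+,u_-,u,z,w][[\hbar]]\,\big/\,\big(u_+u_--\textstyle\prod_j(u-r_j)\big)\, ,$$
because the natural map from the right side to the left is an isomorphism modulo $\hbar$ and both sides are complete and $\hbar$-torsion-free.

The bracket with $w$ is a derivation $v$ of this ring, with $v(w)=0$ and $v\equiv u\,\partial_z$ modulo $\hbar$. Modulo $(u_+,u_-)$, we may write
$$v(u)=\hbar\,\phi,\qquad v(z)=u+\hbar\,\psi,\qquad\text{with }\phi,\psi\in\C[u,z,w][[\hbar]]\, .$$
Apply $v$ to the defining relation, and then substitute $u_\pm=0$ and $u=r_i$. The factor $\prod_{j\neq i}(r_i-r_j)$ is a nonzero element of the domain $\C[z,w][[\hbar]]$, so we may cancel it. This leaves
$$\hbar\,\phi|_{u=r_i}=\big(r_i+\hbar\,\psi|_{u=r_i}\big)\,\frac{\partial r_i}{\partial z}\, .$$
Comparing coefficients of $\hbar^2$, we obtain
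$$a_iz\,\phi_u+\phi_\hbar=a_i^2z+a_i\psi_0\qquad\text{for }i=1,\ldots,m\, ,$$
where $\phi_u$, $\phi_\hbar$, and $\psi_0$ are the values of $\partial\phi/\partial u$, $\partial\phi/\partial\hbar$, and $\psi$ at $u=\hbar=0$. These three polynomials do not depend on $i$. So a quadratic polynomial over $\C[z,w]$ with leading coefficient $z$ has $m\geq3$ distinct roots, which is impossible. Thus $\kappa_c$ does not lift.

In a formal dg Lie algebra, every class of degree two and square zero lifts to a Maurer--Cartan element over $\C[[\hbar]]$. Hence $C(A)$ is not formal.
\end{proof}

\end{document}
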